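# Dynamic (Δ+1)-Coloring by Counting: A Short Deterministic Proof of the $n^{2/3}$ Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flin and Halldórsson proved that a $(\Delta+1)$-coloring of a fully dynamic graph can be maintained against an adaptive adversary in $\tilde O(n^{2/3})$ amortized update time, with high probability. We give a short, self-contained proof that uses only the pigeonhole principle and one count of edges. Our algorithm is deterministic, so it proves a stronger statement. To our knowledge, it is the first deterministic algorithm for this problem with $o(n)$ update time.

## 1. Introduction

A graph on $n$ vertices starts with no edges and undergoes edge insertions and deletions. Its degrees never exceed a known bound $\Delta<n$. After each update we must hold, explicitly in an array, a proper coloring with colors from $[\Delta+1]=\{1,\dots,\Delta+1\}$. An *adaptive* adversary may choose each update after seeing the algorithm's earlier decisions. This is the standard model; see, for example, [AY].

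### Previous results

Scanning the neighbors of one endpoint of each inserted edge gives update time $O(\Delta)$. Against an oblivious adversary, randomized algorithms achieve amortized time $O(\log\Delta)$ [BCHN] and even $O(1)$ [BGKLS, HP]. Against an adaptive adversary, the following bounds are known. All are randomized and hold with high probability.

| Authors | Update time |
|---|---|
| Behnezhad, Rajaraman and Wasim [BRW] | $\tilde O(n^{8/9})$ amortized |
| Flin and Halldórsson [FH] | $\tilde O(n^{2/3})$ amortized |
| Assadi and Yazdanyar [AY] | $\tilde O(\sqrt n)$ amortized |
| Gil and Halldórsson [GH] | $\tilde O(\sqrt n)$ worst case |

Deterministically, a $(1+o(1))\Delta$-coloring can be maintained in polylogarithmic amortized time [BCHN]. For $\Delta+1$ colors, Gil and Halldórsson [GH, §1] note that no deterministic algorithm with $o(n)$ update time was known.

### What is new

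**Theorem.** *There is a deterministic algorithm that maintains a proper $(\Delta+1)$-coloring and, after $O(n)$ initialization time, processes every sequence of $t$ updates in $O(t\,n^{2/3}\log n)$ time.*

The bound holds for every update sequence, so it holds with probability one against every adaptive adversary. It therefore implies the main theorem of [FH] in full.

The simplest earlier proof we know of is the amortized algorithm in [GH, §3]. The proofs in [FH] and [AY] use sparse–dense decompositions, and [AY] also uses entropy compression. The ingredients compare as follows.

| | [FH] | [GH, §3] | This paper |
|---|---|---|---|
| Structure | Sparse–dense decomposition, colorful matchings | Random vertex sample, rules for enlarging it, an edge orientation, heaps of color counts | An auxiliary coloring and a set of exceptions |
| Finding a color | Four vertex types, random trials, color stealing | Two vertex types, random trials among small color classes, color stealing | One procedure, which takes a free color |
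| Analysis | Slack generation, Chernoff bounds | Chernoff and Bernstein inequalities | Counting |

The algorithms of [GH] and [AY] remain faster, and [GH] also recolors only a constant number of vertices per update. Our gains are simplicity and determinism.

### The idea and its sources

A *draft* coloring with slightly too many colors is easy to maintain. Split the vertices into groups, color each group separately, and move a vertex only when it has far too many neighbors in its own group. Moves are rare, so every vertex can keep its neighbors sorted by group.

To get down to $\Delta+1$ colors, give each group its own block of the palette and discard the group's smallest draft classes. Apart from a few exceptions, the group of a vertex now tells us which block contains its color. A vertex can therefore count how many of its neighbors use each block without scanning its neighborhood. Some block has more colors than such neighbors, and only that block needs to be searched for a free color.

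The draft is a variant of the $4\Delta$-coloring warm-up in [BCHN, §2.2], whose edge-counting argument goes back to Lovász [Lov]. Finding a missing color from counts over color ranges is familiar from edge coloring [BCHN], as is discarding the smallest color classes [GNKLT]. Periodic recoloring is used in [BRW, FH], and direct inspection of a few exceptional vertices is used in [GH]. The new step is to use the draft's groups as an index for finding a free color among exactly $\Delta+1$. We use no result from these papers.

## 2. The algorithm

### Parameters

Let $k=\lceil n^{1/3}\rceil$. We aim for $O(k^2)$ operations per update. If $\Delta<k^2$, the neighbor-scanning algorithm already achieves this. So assume $\Delta\ge k^2$, and set

$$m=\lfloor \Delta/k^2\rfloor,\qquad b=\lfloor \Delta/m\rfloor .$$

Since $\Delta<k^3$ and $mk^2\le\Delta<2mk^2$, we have

$$1\le m\le k,\qquad k^2\le b<2k^2 .$$

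Since $mb<\Delta+1\le m(b+1)$, we can split $[\Delta+1]$ into $m$ intervals $C_1,\dots,C_m$, each of size $b$ or $b+1$. We call them *blocks*.

### State

Each vertex $v$ has a *group* $g(v)\in[m]$, a *label* $\ell(v)\in[b+k]$, and a *color* in $[\Delta+1]$. The pairs $(g(v),\ell(v))$ form the draft, and the colors form the output. We also store a set $R$ of exceptional vertices and the sets

$$N_i(v)=\{u : u\text{ is adjacent to }v\text{ and }g(u)=i\}.$$

Besides keeping the output proper, we maintain two invariants.

- **(I1)** Adjacent vertices in the same group have different labels.
- **(I2)** Every vertex $v\notin R$ has a color, and that color lies in $C_{g(v)}$.

Initially $R$ is empty, and all vertices have group 1, label 1, and the same color from $C_1$.

### Updates

To **delete** an edge $uv$, remove $u$ from $N_{g(u)}(v)$ and $v$ from $N_{g(v)}(u)$.

To **insert** an edge $uv$, add $u$ to $N_{g(u)}(v)$ and $v$ to $N_{g(v)}(u)$. Uncolor $v$ and add it to $R$. Call Relabel($v$) and then Color($v$). After every $k^2$ insertions, call Rebuild.

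**Relabel($v$)**

1. If $|N_{g(v)}(v)|\ge b+k$, *move* $v$ to a group $i$ that minimizes $|N_i(v)|$, and update the sets of its neighbors accordingly.
2. Give $v$ a label that no vertex of $N_{g(v)}(v)$ has.

**Color($v$)**, for an uncolored vertex $v\in R$

1. Set $d_i=|N_i(v)|$ for each $i\in[m]$.
2. For each $u\in R$ adjacent to $v$, decrease $d_{g(u)}$ by one. If $u$ has a color, say in $C_j$, also increase $d_j$ by one.
3. Choose $i$ with $d_i<|C_i|$. Give $v$ a color of $C_i$ that none of its neighbors in $N_i(v)\cup R$ has. The vertex $v$ keeps its group and stays in $R$.

**Rebuild**

1. Uncolor all vertices. In each group $i$, match the $b$ most frequent of the $b+k$ labels to distinct colors of $C_i$, breaking ties arbitrarily. Give each vertex whose label is matched the corresponding color.
2. Reset $R$ to be the set of vertices that are still uncolored. Call Color($v$) for each $v\in R$ in turn.

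### Data structures

We count as one *operation* an insertion, deletion, membership test or size query on one of the stored sets, the listing of one of their elements, or an ordinary machine step. An adjacency test is a membership test, because $u$ is adjacent to $v$ exactly when $u\in N_{g(u)}(v)$.

Store all triples $(v,i,u)$ with $u\in N_i(v)$ in lexicographic order, in one balanced search tree with subtree sizes. Each set $N_i(v)$ is then an interval of this tree. Store $R$ in a second tree. Every operation takes $O(\log n)$ time, and initialization takes $O(n)$ time.

## 3. The proof

There is one lemma for each procedure.

**Lemma 1.** *After an edge is inserted at $v$, Relabel($v$) restores (I1). Over the first $t$ updates, all calls to Relabel together take $O(tk^2)$ operations.*

*Proof.* Some group contains at most $\lfloor\Delta/m\rfloor=b$ neighbors of $v$. So after step 1, whether or not $v$ has moved, it has fewer than $b+k$ neighbors in its own group. Step 2 therefore finds an unused label in $O(b+k)=O(k^2)$ operations. Only edges at $v$ could have violated (I1), so (I1) holds again.

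It remains to pay for the moves. Consider the number of edges with both ends in the same group. It starts at zero, and inserting or deleting an edge raises it by at most one. A move lowers it by at least $(b+k)-b=k$. Hence there are at most $t/k$ moves. Each takes $O(m+\Delta)=O(k^3)$ operations, for a total of $O(tk^2)$. ∎

**Lemma 2.** *If (I2) holds, Color($v$) gives $v$ a color that none of its neighbors has, in $O(k^2+|R|)$ operations.*

*Proof.* By (I2),

$$\text{a neighbor }u\notin R\text{ of }v\text{ has its color in }C_i\iff u\in N_i(v). \tag{$*$}$$

Thus step 1 counts each neighbor outside $R$ in the block of its color, and step 2 corrects the counts for the neighbors in $R$. Afterwards, $d_i$ is exactly the number of neighbors of $v$ with a color in $C_i$. Since

$$\sum_i d_i\le\Delta<\sum_i|C_i|,$$

some $i$ has $d_i<|C_i|$. For any such $i$, some color of $C_i$ is used by no neighbor of $v$. By $(*)$, every neighbor with a color in $C_i$ lies in $N_i(v)\cup R$, so step 3 picks such a color.

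Steps 1 and 2 take $O(m+|R|)$ operations. By $(*)$ again, the chosen $i$ satisfies $|N_i(v)\setminus R|\le d_i\le b$. So step 3, which scans $N_i(v)$ and $R$ and crosses off the neighbors' colors in $C_i$, takes $O(b+|R|)$ operations. ∎

**Lemma 3.** *If (I1) holds, Rebuild produces a proper coloring of all vertices that satisfies (I2), with $|R|\le k^2$. It takes $O(k^4)$ operations.*

*Proof.* Two vertices that receive the same color in step 1 have the same group and the same label. By (I1), they are not adjacent. Once $R$ is reset, (I2) holds by construction, and it continues to hold as the vertices of $R$ are colored. By Lemma 2, step 2 completes the coloring properly.

In each group, the $k$ least frequent of the $b+k$ labels account for at most a $k/(b+k)$ fraction of the vertices. Hence

$$|R|\le\frac{k}{b+k}\,n\le\frac{k}{k^2}\,k^3=k^2 .$$

There are $n\le k^3$ vertices and $m(b+k)=O(k^3)$ group–label pairs. So step 1 takes $O(k^3\log k)$ operations, by counting and sorting the frequencies. Step 2 makes at most $k^2$ calls to Color, each taking $O(k^2)$ operations. ∎

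**Proof of the Theorem.** Initially the coloring is proper and both invariants hold. A deletion preserves all three properties.

Consider an insertion of $uv$. Uncoloring $v$ removes the only possible color conflict. Since $v$ joins $R$, changing its group or color cannot violate (I2). Lemma 1 shows that (I1) is restored, and Lemma 2 shows that $v$ is colored properly. Rebuild changes no group or label, so by Lemma 3 it also preserves all three properties. Hence the coloring is proper after every update.

The set $R$ has at most $k^2$ elements initially and after each Rebuild, and it gains at most $k^2$ more before the next one. Thus $|R|\le 2k^2$ at all times. The cost of $t$ updates is as follows.

- Recording the inserted and deleted edges takes $O(t)$ operations.
- The calls to Relabel take $O(tk^2)$ operations, by Lemma 1.
- The at most $t$ calls to Color outside Rebuild take $O(k^2)$ operations each, by Lemma 2.
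- The at most $t/k^2$ calls to Rebuild take $O(k^4)$ operations each, by Lemma 3.

The total is $O(tk^2)$ operations, which is $O(t\,n^{2/3}\log n)$ time. ∎

**Remark.** The implementation above uses space linear in the size of the current graph. With $O(n^2)$ space and initialization time, the logarithm can be removed. Store each set as a doubly linked list with a size counter, and keep tables of pointers to the list entries, indexed by vertex pairs for the sets $N_i(v)$ and by vertices for $R$. Every operation then takes constant time, and the amortized update time is $O(n^{2/3})$.

## References

[AY] S. Assadi and H. Yazdanyar. Dynamic (Δ+1) vertex coloring with adaptive adversaries: Entropy compression to the rescue. arXiv:2610.38787, 2026. To appear in SODA 2027.

[BCHN] S. Bhattacharya, D. Chakrabarty, M. Henzinger and D. Nanongkai. Dynamic algorithms for graph coloring. SODA 2018. arXiv:1711.04355.

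[BGKLS] S. Bhattacharya, F. Grandoni, J. Kulkarni, Q. C. Liu and S. Solomon. Fully dynamic (Δ+1)-coloring in O(1) update time. *ACM Transactions on Algorithms*, 2022. arXiv:1910.02063.

[BRW] S. Behnezhad, R. Rajaraman and O. Wasim. Fully dynamic (Δ+1) coloring against adaptive adversaries. SODA 2025. arXiv:2411.04418.

[FH] M. Flin and M. M. Halldórsson. Faster dynamic (Δ+1)-coloring against adaptive adversaries. ICALP 2025, LIPIcs 334, 79:1–79:21. arXiv:2504.19729.

[GH] Y. Gil and M. M. Halldórsson. Dynamic (Δ+1)-coloring against an adaptive adversary: Faster, simpler, worst-case, and bounded recourse. arXiv:2610.26182, 2026. To appear in SODA 2027.

[GNKLT] H. N. Gabow, T. Nishizeki, O. Kariv, D. Leven and O. Terada. Algorithms for edge-coloring graphs. Technical report, Tohoku University, 1985.

[HP] M. Henzinger and P. Peng. Constant-time dynamic (Δ+1)-coloring. STACS 2020.

[Lov] L. Lovász. On decomposition of graphs. *Studia Scientiarum Mathematicarum Hungarica* 1 (1966), 237–238.
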